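\documentclass{amsart}
\usepackage{amssymb, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\laur}{\langle\!\langle Q,\tau\rangle\!\rangle}

\begin{document}

\title[Parabolic induction for quantum cohomology]{Parabolic induction for quantum cohomology:\\ from $QH^*_L(F)$ to $QH^*(G\times^PF)$}
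\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a parabolic subgroup of a semisimple group $G$, with Levi subgroup $L$, and let $F$ be any smooth projective $L$-variety. We prove that the induction isomorphism $H^*_L(F)\cong H^*_G(G\times^PF)$ deforms to an isomorphism of big quantum cohomology rings and of quantum connections. If $G\times^PF$ is Fano, it deforms to an isomorphism of small quantum cohomology rings. We deduce an explicit presentation of $QH^*(G\times^PF)$: the relations say that an element of the Langlands dual Lie algebra, built from the Seidel elements of $F$, is nilpotent. This extends the theorems of Kim and Peterson from flag varieties to all homogeneous fiber bundles over them.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply-connected complex semisimple group, and let $P$ be a parabolic subgroup with Levi subgroup $L$. A smooth projective $L$-variety $F$ gives a homogeneous fiber bundle
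$$F\longrightarrow X=G\times^PF\longrightarrow G/P.$$
The classical cohomology of $X$ is computed in two steps. First, $H^*_G(X)=H^*_L(F)$. Second, $H^*(X)$ is the quotient of this ring by the Weyl group invariants of positive degree. Neither step has an evident analog for the quantum cohomology of $X$ in terms of that of $F$, because most rational curves in $X$ do not lie in a fiber.

When $F$ is a point, the ring $QH^*(X)$ is described by Kim's theorem \cite{kim} for $P=B$, and by Peterson's theorem \cite{peterson}, proved in general by Chow \cite{chow}, for any $P$. The first case with a nontrivial fiber is $P/B\to G/B\to G/P$. There Leung and Li \cite{leungli} and Li \cite{li} found a filtration of $QH^*(G/B)$ whose associated graded algebra contains $QH^*(G/P)$, and Li asked for a conceptual explanation of this functorial behavior. We show that there is an exact relationship between the fiber and the total space. It needs no filtration, and it holds for every fiber. Precise statements are Theorems \ref{thmind} and \ref{thmrel}.

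\bigskip

\noindent\textbf{Main Theorem.}
{\itshape For every smooth projective $L$-variety $F$, the identification $H^*_L(F)=H^*_G(X)$ deforms to an isomorphism $QH^*_L(F)\cong QH^*_G(X)$ of big quantum cohomology rings. Under it, $QH^*(X)$ is the quotient of $QH^*_L(F)$ by the equations which say that
$$\mathcal{L}=\xi+\sum_{i=1}^n f_i+\sum_{\alpha\in R^+\setminus R_P^+}S_{\alpha^\vee}E^{[\alpha]}$$
is a nilpotent element of the Langlands dual Lie algebra. If $X$ is Fano, both statements hold for the small quantum cohomology rings.}

\bigskip

\noindent Here all rings are taken over the Novikov ring of $X$, $\xi$ is the equivariant parameter, the $f_i$ are negative simple root vectors, and the $S_{\alpha^\vee}$ are Seidel elements of $F$. The vectors $E^{[\alpha]}$ are explicit and do not depend on $F$. So the curves which project nontrivially to $G/P$ do not change the isomorphism class of the equivariant ring. They only change the way in which $H^*_G(\mathrm{pt})$ sits inside it. The cohomology of $F$ need not be generated by divisors, its torus fixed points need not be isolated, and its quantum cohomology need not be semisimple.

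\begin{example}\label{extoy}
Take $G=SL(3,\C)$, $L\cong GL(2,\C)$ and $F=P/B\cong\PP^1$. Then
$$QH^*_L(F)=\C[c_1,c_2,h,q_1]/(h^2+c_1h+c_2-q_1).$$
The Main Theorem says that $QH^*(G/B)$ is obtained by adjoining $q_2$ and imposing the following identity of polynomials in $u$:
$$(u^2-c_1u+c_2)(u+c_1)+q_2(h+u)=u^3.$$
For $F=\mathrm{pt}$ it says that $QH^*(\PP^2)$ is the quotient of $\C[c_1,c_2,q]$ by
$$(u^2-c_1u+c_2)(u+c_1)+q=u^3.$$
The morphism of \cite[Example 1.2]{li} sends $q$ to $q_2h$. The remaining term $q_2u$ is what the associated graded algebra discards.
\end{example}

Teleman \cite{teleman} proposed that the quantum cohomology of a $G$-variety defines a Lagrangian in the regular centralizer of the dual group, and that induction along a flag variety is governed by a correspondence between these spaces for $L$ and for $G$. The Main Theorem proves a precise form of this expectation. A related embedding of Toda phase spaces was studied in \cite{fkprw}. The known formulas for fiber bundles, such as those of Brown \cite{brown} for toric bundles and of Iritani and Koto \cite{ik} for projective bundles, allow any base but need a special fiber. We do not know of an earlier result for an arbitrary fiber with nonabelian structure group.

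Our main tool is the shift operators, which go back to Seidel \cite{seidel} and to \cite{bmo}, in the form given by Iritani \cite{ir1}. Gonz\'alez, Mak and Pomerleano \cite{gmp} showed that they extend to an action of the affine nil-Hecke algebra (see also \cite{ccl}). The new step is to conjugate the quadratic invariant by one particular element of that algebra. The result lifts a character of $L$ to an operator on the quantum cohomology of $X$, and gives a differential equation that removes the Novikov variables of the base. We integrate this equation in the way Iritani \cite{ir2} integrates Seidel elements of toric manifolds. Kim's theorem is then used, once, to identify the relations. We make no claim about Schubert bases, which our isomorphism does not preserve in general.

Section 2 fixes notations and states the results. Section 3 constructs the isomorphism, and section 4 computes the relations. Section 5 gives the consequences for flag varieties, projective bundles and general equivariant morphisms to $G/P$. The appendix proves the nil-Hecke congruence in the generality that we need.

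\section{Main results}

\subsection{Notations}
Let $T\subset B\subset P\subsetneq G$ with $T\subset L$, and let $\ft$ be the Lie algebra of $T$. We write $\Delta=\{\alpha_1,\dots,\alpha_n\}$, $R^+$ and $W$ for the simple roots, the positive roots and the Weyl group of $G$. Those of $L$ are $\Delta_P$, $R_P^+$ and $W_P$, and $w_P$ is the longest element of $W_P$. Let $\omega_1,\dots,\omega_n$ be the fundamental weights. Fix a $W$-invariant, positive definite, integral form $(\cdot,\cdot)$ on the coroot lattice $Q^\vee$, and put
$$R^P=R^+\setminus R_P^+,\qquad \lambda=\sum_{\alpha\in R^P}\alpha^\vee,\qquad \Lambda=\sum_{\alpha\in R^P}\Z_{\geq 0}\,\alpha^\vee .$$
Then $\lambda$ is fixed by $W_P$, and $\langle\alpha,\lambda\rangle>0$ for all $\alpha\in R^P$.

We identify $H^*_T(\mathrm{pt})$ with $\C[\ft]$, and denote by $\xi$ the generic point of $\ft$. Let $z$ be one more variable. Let $K$ be the fraction field of $\C[\ft][z]$, and let $\cO\subset K$ consist of the functions with no pole along $z=0$. For $\mu\in Q^\vee$, let $t_\mu$ be the automorphism $g(\xi,z)\mapsto g(\xi-z\mu,z)$ of $K$.

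Let $F$ be a smooth connected projective $L$-variety, on which $P$ acts through $L$. Let $i:F\to X=G\times^PF$ be the inclusion of the fiber over the base point. Below, $Y$ stands for $X$ with its $G$-action or for $F$ with its $L$-action. Cohomology is taken in even degrees, with complex coefficients, and is graded by complex degree. The module $H_T^*(Y)$ is free over $\C[\ft]$. We set
$$\mathcal H_Y=H^*_T(Y)\otimes_{\C[\ft]}K=H^*(Y^T)\otimes K .$$
The map $i^*$ identifies $H_G^*(X)=H_T^*(X)^W$ with $H_L^*(F)=H^*_T(F)^{W_P}$. We denote this ring by $\sH$. Its part of degree one is $\sH^1=H^2(X)$.

Let $N$ be $H_2(X,\Z)$ modulo torsion, and let $\Eff\subset N$ be the monoid of effective classes. Curve classes of $F$ are viewed in $N$. For $x\in X^T$ and $\mu\in Q^\vee$, define $d_x(\mu)\in N$ by
$$D\cdot d_x(\mu)=-\langle D|_x,\mu\rangle\qquad (D\in\sH^1).$$
If $x\in F^T$ and $\alpha\in R^P$, then the root subgroup of $\alpha$ fixes $x$. The orbit of $x$ under the corresponding $SL(2,\C)$ is therefore a rational curve, and its class is $d_x(\alpha^\vee)$. Hence
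\begin{equation}\label{eqeff}
d_x(\Lambda)\subset\Eff\qquad\text{for all }x\in F^T.
\end{equation}
Let $D_\lambda\in \sH^1$ be the class with $i^*D_\lambda=-(\lambda,\xi)$. It is the pullback of an ample class on $G/P$. We call $D_\lambda\cdot\beta$ the \textbf{height} of $\beta\in N$ and of the Novikov monomial $Q^\beta$. For $x\in F^T$, the height of $d_x(\mu)$ is $(\lambda,\mu)$.

Choose a homogeneous $\C$-basis $\{\phi_a\}$ of $\sH$ and write $\tau=\sum\tau_a\phi_a$. We use $\sigma=\sum \sigma_a\phi_a$ for a second copy of $\tau$. We set $\deg z=1$, $\deg Q^\beta=c_1(X)\cdot\beta$ and $\deg\tau_a=1-\deg\phi_a$. For a vector space $V$, let $V[[Q,\tau]]$ consist of all sums $\sum_{\beta\in\Eff}v_\beta Q^\beta$ with $v_\beta\in V[[\tau]]$. We also need a larger space $V\laur$. Fix an ample class $\omega$ on $X$. We allow $\beta$ to run over any subset of $N$ on which the height is bounded below, and which has only finitely many elements whose height and $\omega$-degree are below given bounds. An \emph{operator} is such a series whose coefficients are $\C[z]$-linear maps. Derivations act on operators coefficientwise.

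Let $\star_\tau$ be the big equivariant quantum product on $H_T^*(Y)[[Q,\tau]]$. It preserves $\sH[[Q,\tau]]$. We denote the two resulting rings by $QH^*_G(X)_\tau$ and $QH^*_L(F)_\tau$. The fundamental solution is
$$M_Y(\tau)\,\phi=\phi+\sum_{(\beta,k)\neq(0,0)}\frac{Q^\beta}{k!}\,\mathrm{ev}_{1*}\Big(\frac{\mathrm{ev}_2^*\phi\,\prod_{j=3}^{k+2}\mathrm{ev}_j^*\tau}{z-\psi_1}\cap[\overline{M}_{0,k+2}(Y,\beta)]^{\mathrm{vir}}\Big).$$
By virtual localization, it is an invertible $K$-linear operator on $\mathcal H_Y[[Q,\tau]]$. It has degree $0$ and commutes with the Weyl group. With $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$ for $D\in\sH^1$, the topological recursion relation and the divisor equation read
\begin{equation}\label{eqqde}
z\frac{\partial M_Y}{\partial\tau_a}=M_Y\circ(\phi_a\star_\tau),\qquad z\,\partial_DM_Y+D\, M_Y=M_Y\circ(D\star_\tau).
\end{equation}

\subsection{Shift operators}
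For $\mu\in Q^\vee$ we define an operator $\cS^Y_\mu$ on $\mathcal H_Y\laur$. Let $Z$ be a component of $Y^T$ and let $x\in Z$. On the summand $H^*(Z)\otimes K$ we put
\begin{equation}\label{eqshift}
\cS_\mu^Y=Q^{d_x(\mu)}\prod_r\frac{\prod_{c\leq 0}(r+cz)}{\prod_{c\leq-\langle r|_x,\mu\rangle}(r+cz)}\ t_\mu,
\end{equation}
where $r$ runs over the equivariant Chern roots of the normal bundle of $Z$ in $Y$. One checks from this formula that $\cS^Y_\mu\cS^Y_\nu=\cS^Y_{\mu+\nu}$, that $w\cS^Y_\mu w^{-1}=\cS^Y_{w\mu}$ for $w$ in the Weyl group of the acting group, and that $\cS^Y_\mu$ commutes with $z\partial_D+D$. The operator $\cS^X_\mu$ has degree $0$. The \textbf{shift operator} is
$$\bS^Y_\mu=M_Y(\tau)^{-1}\,\cS^Y_\mu\,M_Y(\tau).$$

\begin{prop}\label{propshift}
\begin{enumerate}
\item $\bS^Y_\mu$ preserves $H_T^*(Y)[z]\laur$.
\item Let $\alpha$ be a root of the group acting on $Y$. On this module we have $s_\alpha\equiv\mathrm{id}$ modulo $\alpha$, and $\bS^Y_{\alpha^\vee}\equiv s_\alpha$ modulo $\alpha-z$.
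\end{enumerate}
\end{prop}

Part (1) is Iritani's theorem \cite[Theorem 3.14]{ir1}, up to a Novikov monomial in the normalization. See \cite[\S2]{ir3} for the version with a $\C$-basis of parameters. Part (2) is the congruence behind the nil-Hecke action of \cite{gmp}, and we prove it in the appendix.

The \textbf{Seidel elements} of $F$ are $S_\mu=S_\mu(\tau)=\bS^F_\mu(1)|_{z=0}$. By \eqref{eqqde}, the operator $\bS_\mu^F|_{z=0}$ commutes with all $\phi_a\star_\tau$. It is $\C[\ft]$-linear, and $\sH$ spans $H_T^*(F)$ over $\C[\ft]$. So it is quantum multiplication by $S_\mu$, and $S_\mu\star_\tau S_\nu=S_{\mu+\nu}$.

Let $\cD$ be the ring of formal difference operators $\sum_{\nu\in\Lambda}g_\nu t_\nu$ with $g_\nu\in K$. We give $t_\nu$ the height $(\lambda,\nu)$. Only finitely many $\nu\in\Lambda$ have a given height, and only $\nu=0$ has height zero. The subring $\cD_\cO$ of operators with coefficients in $\cO$ is commutative modulo $z$. We let $\cD$ act on $\mathcal H_F\laur$ by $t_\nu\mapsto\cS^F_\nu$. This action respects heights. By \eqref{eqeff}, it involves only $Q^\beta$ with $\beta\in\Eff$.

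\subsection{Main results}

\begin{thm}\label{thmind}
There is an element $\cZ\in\cD$, equal to $1$ in height zero and independent of $F$, with the following property. For every $F$ there are
$$\tau(\sigma)\in\sH[[Q,\sigma]]\qquad\text{and}\qquad\Psi\in\mathrm{End}_{\C[z]}(\sH[z])[[Q,\sigma]],$$
homogeneous of degrees $1$ and $0$, and equal to $\sigma$ and $\mathrm{id}$ in height zero, such that:
\begin{enumerate}
\item $i^*M_X(\tau(\sigma))\,\Psi=\cZ\, M_F(\sigma)$ on $\sH[z]$.
\item $\Psi$ intertwines the quantum connection of $F$ with the pullback of that of $X$. The differential $\kappa:\phi_a\mapsto\partial\tau/\partial\sigma_a$ is an isomorphism of graded $\C[[Q,\sigma]]$-algebras
$$\kappa:\ QH^*_L(F)_\sigma\overset{\cong}{\longrightarrow}QH_G^*(X)_{\tau(\sigma)}.$$
\item If $X$ is Fano, then $\kappa|_{\sigma=0}$ is an isomorphism between the small equivariant quantum cohomology rings of $F$ and of $X$, both taken over the monoid algebra $\C[\Eff]$.
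\end{enumerate}
\end{thm}

The change of variables $\sigma\mapsto\tau(\sigma)$ is invertible. So the theorem describes the whole big quantum cohomology of $X$.

To state the relations, let $G^\vee$ be the Langlands dual group, with Lie algebra $\mathfrak g^\vee$ and maximal torus $T^\vee=\mathrm{Hom}(Q^\vee,\C^*)$. We identify the Cartan subalgebra of $\mathfrak g^\vee$ with $\ft$, so that the root $\alpha^\vee$ becomes the function $(\alpha^\vee,\cdot)$. We extend $(\cdot,\cdot)$ and every $I\in\C[\ft]^W$ invariantly to $\mathfrak g^\vee$. Choose root vectors $e_i$, $f_i$ for the roots $\alpha_i^\vee$, $-\alpha_i^\vee$ with $(e_i,f_i)=-\frac12(\alpha_i^\vee,\alpha_i^\vee)$, and put
$$\zeta=\xi+\sum_{\alpha_j\in\Delta_P}f_j .$$
The span of the root spaces for $\alpha^\vee$, $\alpha\in R^P$, is stable under $\mathrm{ad}\,\zeta$, which has the distinct eigenvalues $(\alpha^\vee,\xi)$ on it. So over $\C(\ft)$, each vector $v$ in this span has a unique decomposition $v=\sum_{\alpha\in R^P}v^{[\alpha]}$ into eigenvectors.

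\begin{thm}\label{thmrel}
For each $\alpha_i\in\Delta\setminus\Delta_P$, there is a unique root vector $E_i\in\mathfrak g^\vee$ for the root $w_P\alpha_i^\vee$ such that
\begin{equation}\label{eqnorm}
E_i^{[\alpha_i]}=\prod_{\alpha\in R_P^+}(-\alpha)^{\langle\alpha,\alpha_i^\vee\rangle}\ e_i .
\end{equation}
Put $E=\sum_{\alpha_i\notin\Delta_P} E_i$ and
$$\mathcal L=\xi+\sum_{i=1}^nf_i+\sum_{\alpha\in R^P}S_{\alpha^\vee}(\sigma)\,E^{[\alpha]}.$$
Then for every $F$ and every $I\in\C[\ft]^W=H_G^*(\mathrm{pt})$ we have
$$\kappa^{-1}(I)=I(\mathcal L),$$
where the right side is computed with the quantum product of $F$. In particular it lies in $QH^*_L(F)_\sigma$. If $I_1,\dots,I_n$ are homogeneous generators of $\C[\ft]^W$, and $\bar\tau$ is the non-equivariant limit of $\tau(\sigma)$, then
$$QH^*(X)_{\bar\tau}\ \cong\ QH^*_L(F)_\sigma\big/\big(I_1(\mathcal L),\dots,I_n(\mathcal L)\big).$$
If $X$ is Fano, the same presentation holds for the small quantum cohomology rings over $\C[\Eff]$.
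\end{thm}

\section{Proof of Theorem \ref{thmind}}

Let $\cJ$ be the restriction of $i^*M_X(\tau)$ to $\sH[z]$. It is an operator with values in $\mathcal H_F$. By a \emph{polynomial operator} we mean an element of $\mathrm{End}_{\C[z]}(\sH[z])\laur$. We call an operator \emph{effective} if it involves only $Q^\beta$ with $\beta\in\Eff$. Let $\varepsilon$ be the derivation which multiplies a term of height $h$ by $h$. It is defined on $\cD$ and on operators, where it equals $\partial_{D_\lambda}$.

The proof rests on three statements. The first is elementary.

\begin{lemma}\label{lemJ}
The part of $\cJ$ of height zero is $M_F(\tau)$. If $\mathbb A$ is a nonzero polynomial operator, then $\cJ\mathbb A\neq0$. If $\cJ\mathbb A$ is effective, then so is $\mathbb A$.
\end{lemma}

The second produces an operator for $X$ whose leading term is a shift operator for $F$.

\begin{prop}\label{propM}
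There is an element $\mathbf n\in\cD_\cO$, equal to $1$ in height zero and independent of $F$, and there is an invertible polynomial operator $\mathbb M$, such that
$$\cJ\,\mathbb M=\mathbf n\,\cS^F_{-\lambda}\,\cJ .$$
The element $\mathbf n$ acts with degree $0$.
\end{prop}

The third is the differential equation that we will integrate.

\begin{prop}\label{propB}
There is an element $\mathbf b\in\cD_\cO$, independent of $F$, and there is an effective polynomial operator $\mathbb B$, such that
$$z\,\varepsilon(\cJ)=\mathbf b\,\cJ+\cJ\,\mathbb B .$$
Both $\mathbf b$ and $\mathbb B$ vanish in height zero and act with degree $1$.
\end{prop}

\subsection{Proofs of Lemma \ref{lemJ} and Proposition \ref{propM}}

\begin{proof}[Proof of Lemma \ref{lemJ}]
A stable map of height zero lies in a fiber, so the moduli space of such maps is $G\times^P\overline M_{0,k}(F,\beta)$. In genus zero the tangent bundle of the base contributes no obstructions. Hence the virtual class restricts to that of $\overline M_{0,k}(F,\beta)$, which gives the first claim.

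The coefficient of $Q^0$ in $\cJ$ is $e^{\tau/z}$ times the inclusion $\sH[z]\subset\mathcal H_F$, so it is injective. Order classes first by height and then by $\omega$-degree, and write $\mathbb A=\sum\mathbb A_\beta Q^\beta$. Take $\beta$ minimal with $\mathbb A_\beta\neq0$. Then the coefficient of $Q^\beta$ in $\cJ\mathbb A$ is $e^{\tau/z}\mathbb A_\beta\neq0$. If $\mathbb A$ is not effective, take instead $\beta$ minimal among the non-effective classes with $\mathbb A_\beta\neq 0$. For $0\neq\beta'\in\Eff$, the class $\beta-\beta'$ is smaller and not effective. So the same formula for the coefficient holds, and $\cJ\mathbb A$ is not effective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propM}]
The affine Weyl group $W_{\mathrm{af}}=\{t_\mu w\}$ acts on $K$. Its roots are the functions $\alpha+mz$, and such a root is positive if $m>0$, or if $m=0$ and $\alpha>0$. The simple roots are the $\alpha_i$ and the $z-\theta$, where $\theta$ is the highest root of a simple factor. The reflection in $z-\theta$ is $t_{\theta^\vee}s_\theta$.

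Let the twisted group ring $K\rtimes W_{\mathrm{af}}$ act on $\mathcal H_X\laur$, with $W$ acting as usual and $t_\mu$ acting by $\bS^X_\mu$. By Proposition \ref{propshift}, the operator $\partial_a=a^{-1}(1-s_a)$ preserves $H_T^*(X)[z]\laur$ for every simple affine root $a$. We recall the standard properties of these elements \cite{kk}. The product $\partial_w$ along a reduced word of $w$ depends only on $w$. We have $\partial_v\partial_w=\partial_{vw}$ if lengths add, and $\partial_v\partial_w=0$ otherwise. Moreover
$$\partial_w=\sum_{v\leq w}c_v\,v,\qquad c_w=\prod_{a>0,\ w^{-1}a<0}(-a)^{-1}.$$
Each $c_v$ is homogeneous of degree $-\ell(w)$. Its denominator is a product of affine roots, so $c_v\in\cO$.

Take $w=t_{-\lambda}$. Since $w^{-1}(\alpha+mz)=\alpha+(m-\langle\alpha,\lambda\rangle)z$, we get
\begin{equation}\label{eqcw}
c_w=\prod_{\alpha\in R^P}\ \prod_{m=0}^{\langle\alpha,\lambda\rangle-1}(-\alpha-mz)^{-1}.
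\end{equation}
If $\alpha_i\notin\Delta_P$, then $w^{-1}\alpha_i<0$, so $\partial_{\alpha_i}\partial_w=0$. If $\alpha_i\in\Delta_P$, then $s_{\alpha_i}w=ws_{\alpha_i}>w$, so $\partial_{\alpha_i}\partial_w=\partial_w\partial_{\alpha_i}$. Hence $\partial_w$ maps $W$-invariant vectors to $W$-invariant vectors. Its restriction to them is a polynomial operator
\begin{equation}\label{eqM}
\mathbb M=\sum_\mu g_\mu\,\bS^X_\mu,\qquad g_\mu=\sum_{v\in t_\mu W}c_v\in\cO .
\end{equation}
As $w\alpha_i>0$ for all $i$, the element $w$ is minimal in $wW$. Therefore $g_{-\lambda}=c_w$.

If $g_\mu\neq0$, then $t_\mu W$ contains an element below $t_{-\lambda}$. By the usual description of the Bruhat order on $W_{\mathrm{af}}/W$, this forces $\mu$ to be a weight of the irreducible $G^\vee$-module with lowest weight $-\lambda$. Since $\lambda$ is fixed by $W_P$, that module is generated from its lowest weight vector by the root vectors for $\alpha^\vee$, $\alpha\in R^P$. So $\mu\in-\lambda+\Lambda$.

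The normal bundle of $F$ in $X$ is trivial, with weights $-\alpha$ for $\alpha\in R^P$. Thus \eqref{eqshift} gives
$$i^*\cS^X_\mu=\gamma_\mu\,\cS^F_\mu\, i^*,\qquad\gamma_\mu=\prod_{\alpha\in R^P}\frac{\prod_{c\leq0}(-\alpha+cz)}{\prod_{c\leq\langle\alpha,\mu\rangle}(-\alpha+cz)}\in\cO .$$
By \eqref{eqcw} we have $g_{-\lambda}\gamma_{-\lambda}=1$. So $\mathbf n=\sum_\mu g_\mu\gamma_\mu t_{\mu+\lambda}$ lies in $\cD_\cO$, equals $1$ in height zero, and satisfies $\cJ\mathbb M=\mathbf n\,\cS^F_{-\lambda}\cJ$. All terms of \eqref{eqM} have the same degree, so $\mathbf n$ acts with degree $0$.

It remains to invert $\mathbb M$. Compare the terms of lowest height in the last identity, using Lemma \ref{lemJ}. The part of $\mathbb M$ of lowest height is
$$M_F^{-1}\cS^F_{-\lambda}M_F=\bS^F_{-\lambda}.$$
The operators $\bS^F_{\pm\lambda}$ commute with $W_P$, so by Proposition \ref{propshift} (1) they are mutually inverse polynomial operators. Therefore $\bS^F_\lambda\mathbb M$ is the identity plus terms of positive height, and a geometric series inverts it.
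\end{proof}

\subsection{Proof of Proposition \ref{propB}}
Let $C=\frac12(\xi,\xi)\in H^*_G(\mathrm{pt})$. Multiplication by $C$ is a polynomial operator, and it commutes with $\cJ$. By \eqref{eqM},
$$C\mathbb M-\mathbb MC=\sum_\mu g_\mu\,\big(C-t_\mu(C)\big)\,\bS^X_\mu .$$
The coefficients on the right lie in $z\cO$. As $H_T^*(X)[z]$ is free over $\C[\ft][z]$, it follows that the polynomial operator on the left is divisible by $z$. So
$$\mathbb P=z^{-1}(C\mathbb M-\mathbb MC)\,\mathbb M^{-1}+\tfrac z2(\lambda,\lambda)$$
is a polynomial operator. Put
$$C'=t_{-\lambda}(C)=C+z(\lambda,\xi)+\tfrac{z^2}2(\lambda,\lambda),\qquad\mathbf b=z^{-1}(C'\mathbf n-\mathbf nC')\,\mathbf n^{-1}.$$
Since $\cD_\cO$ is commutative modulo $z$, we have $\mathbf b\in\cD_\cO$. It vanishes in height zero and acts with degree $1$. Proposition \ref{propM} gives
\begin{equation}\label{eqP}
\cJ\,\mathbb P=\Big(z^{-1}(C-\mathbf nC'\mathbf n^{-1})+\tfrac z2(\lambda,\lambda)\Big)\cJ=\big(\mathbf b-(\lambda,\xi)\big)\cJ .
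\end{equation}
The right side is effective, so $\mathbb P$ is effective by Lemma \ref{lemJ}.

On the other hand, the second equation of \eqref{eqqde} for $D=D_\lambda$, restricted to $F$, is
$$z\,\varepsilon(\cJ)-(\lambda,\xi)\cJ=\cJ\circ(D_\lambda\star_\tau).$$
Combining it with \eqref{eqP}, we obtain the required identity with $\mathbb B=(D_\lambda\star_\tau)-\mathbb P$. Its part of height zero says that $M_F(\tau)$ kills the part of $\mathbb B$ of height zero, so that part vanishes. The identity also shows that $\mathbb B$ has degree $1$.\qed

\subsection{Proof of Theorem \ref{thmind} (1)}
Define $\cZ\in\cD$ by the equation
\begin{equation}\label{eqZ}
z\,\varepsilon(\cZ)=\mathbf b\,\cZ
\end{equation}
and the condition $\cZ=1$ in height zero. Since $\mathbf b$ vanishes in height zero, this determines $\cZ$ by induction on the height. Put $\cU=\cZ^{-1}\cJ$. By Proposition \ref{propB} and \eqref{eqqde},
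\begin{equation}\label{eqU}
z\,\varepsilon(\cU)=\cU\,\mathbb B,\qquad z\frac{\partial\,\cU}{\partial\tau_a}=\cU\circ(\phi_a\star_\tau).
\end{equation}
The derivations $\varepsilon$ and $\partial/\partial\tau_a$ commute. Together with Lemma \ref{lemJ}, this shows that $\mathbb B$ commutes with $\phi_a\star_\tau$ modulo $z$. The $\phi_a$ form a basis of $\sH$ over $\C$, so
$$\mathbb B|_{z=0}=v(\tau)\star_\tau,\qquad\text{where } v(\tau)=\mathbb B(1)|_{z=0}\in\sH[[Q,\tau]].$$

The series $v$ vanishes in height zero. So induction on the height gives a unique $\tau(\sigma)\in\sH[[Q,\sigma]]$ which equals $\sigma$ in height zero and satisfies
$$\varepsilon(\tau(\sigma))=-v(\tau(\sigma)).$$
We may substitute $\tau(\sigma)$ into any effective operator, since each monomial in $Q$ and $\sigma$ receives only finitely many contributions. Let $\widetilde\cU=\cU|_{\tau=\tau(\sigma)}$. By \eqref{eqU} and the chain rule,
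$$\varepsilon(\widetilde\cU)=\widetilde\cU\,\mathbb B',\qquad\mathbb B'=z^{-1}\big(\mathbb B-\mathbb B|_{z=0}\big)\big|_{\tau=\tau(\sigma)} .$$
The point is that $\mathbb B'$ has no pole in $z$. It is an effective polynomial operator, and it vanishes in height zero. So there is a unique effective polynomial operator $\Psi$ which equals $\mathrm{id}$ in height zero and satisfies $\varepsilon(\Psi)=-\mathbb B'\Psi$.

Now $\varepsilon(\widetilde\cU\Psi)=0$. Hence $\widetilde\cU\Psi$ equals its part of height zero, which is $M_F(\sigma)$ by Lemma \ref{lemJ}. This is the identity in (1). The recursions show that $\cZ$, $\tau(\sigma)$ and $\Psi$ have degrees $0$, $1$ and $0$.\qed

\subsection{Proof of Theorem \ref{thmind} (2) and (3)}
Apply $z\,\partial/\partial\sigma_a$ to the identity in (1). Using \eqref{eqqde} on both sides, and cancelling the injective operator $\cJ|_{\tau=\tau(\sigma)}$, we get
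$$z\frac{\partial\Psi}{\partial\sigma_a}+\big(\kappa(\phi_a)\star_{\tau(\sigma)}\big)\circ\Psi=\Psi\circ(\phi_a\star_\sigma).$$
The product on the left is that of $X$, and the product on the right is that of $F$. This says that $\Psi$ intertwines the connections. For $\Psi_0=\Psi|_{z=0}$ it gives $\Psi_0(\phi\star\phi')=\kappa(\phi)\star\Psi_0(\phi')$. In particular
\begin{equation}\label{eqpsi}
\Psi_0(\phi)=\kappa(\phi)\star\Psi_0(1),
\end{equation}
and so $\kappa(\phi\star\phi')\star\Psi_0(1)=\kappa(\phi)\star\kappa(\phi')\star\Psi_0(1)$. In height zero we have $\Psi_0(1)=1$ and $\kappa=\mathrm{id}$. Thus $\Psi_0(1)$ is a unit and $\kappa$ is bijective, which proves (2).

If $X$ is Fano, then $\deg Q^\beta>0$ for all $0\neq\beta\in\Eff$, and only finitely many effective classes have a given degree. The series $\tau(0)$ has degree $1$ and no constant term, so it is a scalar multiple of the unit class. Therefore $\star_{\tau(0)}$ is the small quantum product. The maps $\kappa^{\pm1}|_{\sigma=0}$ have degree $0$, so they preserve $\sH\otimes\C[\Eff]$. This proves (3).\qed

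\section{Proof of Theorem \ref{thmrel}}

We first show that $\kappa^{-1}(I)$ is a universal expression in the Seidel elements. We then determine this expression from the single fiber $F=P/B$.

\begin{lemma}\label{lemuniv}
For $I\in\C[\ft]^W$ there are $I_\nu\in\C(\ft)$, $\nu\in\Lambda$, independent of $F$, such that $\kappa^{-1}(I)=\sum_{\nu\in\Lambda}I_\nu\,S_\nu(\sigma)$ for every $F$.
\end{lemma}

\begin{proof}
We claim that $\cZ^{-1}\cD_\cO\cZ\subset\cD_\cO$. Let $\mathbf a\in\cD_\cO$ be of pure height $k$. By \eqref{eqZ},
$$(\varepsilon-k)(\cZ^{-1}\mathbf a\cZ)=\cZ^{-1}\,z^{-1}(\mathbf{ab}-\mathbf{ba})\,\cZ .$$
The element $z^{-1}(\mathbf{ab}-\mathbf{ba})$ lies in $\cD_\cO$ and has only terms of height greater than $k$. Induction on $h$, for all $\mathbf a$ and $k$ at once, now shows that the part of $\cZ^{-1}\mathbf a\cZ$ of height $k+h$ lies in $\cD_\cO$. This proves the claim.

Write $\cZ^{-1}I\cZ=\sum_\nu I_\nu(\xi,z)t_\nu$ with $I_\nu(\xi,z)\in\cO$. Multiplication by $I$ commutes with $i^*M_X$. So Theorem \ref{thmind} (1) gives
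$$\Psi^{-1}I\,\Psi=\sum_\nu I_\nu(\xi,z)\,\bS_\nu^F\qquad\text{on }\sH[z].$$
Apply both sides to $1$ and set $z=0$. By \eqref{eqpsi}, the left side becomes $\kappa^{-1}(I)$.
\end{proof}

\subsection{Seidel elements of $P/B$}
In this subsection $F=P/B$, $X=G/B$ and $\sigma=0$. Let $o\in F$ be the base point. Let $p_k\in\sH^1$ be the class with $p_k|_o=\omega_k$, and put $q_k=Q^{d_o(\alpha_k^\vee)}$. Then $\C[\Eff]=\C[q_1,\dots,q_n]$ and $\partial_{p_k}=-q_k\,\partial/\partial q_k$. We write $\xi=\sum\xi_k\alpha_k^\vee$ and $p=\sum p_k\alpha_k^\vee$, and we set
$$y=p+\sum_{j=1}^n(f_j+q_je_j),\qquad y_P=p+\sum_{\alpha_j\in\Delta_P}(f_j+q_je_j).$$
Let $L^\vee\subset G^\vee$ be the Levi subgroup given by $\Delta_P$. We use the equivariant form of Kim's theorem, for $G$ and for $L$.

\begin{prop}[Kim \cite{kim}]\label{propkim}
In the small ring $QH_G^*(G/B)$ we have $I(y)=I$ for all $I\in\C[\ft]^W$. In the small ring $QH^*_L(P/B)$ we have $I(y_P)=I$ for all $I\in\C[\ft]^{W_P}$, where $I$ is extended invariantly to the Lie algebra of $L^\vee$.
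\end{prop}

Our normalization of $(e_j,f_j)$ is the one for which the quadratic invariant gives the relation $(\xi,\xi)=(p,p)-\sum(\alpha_j^\vee,\alpha_j^\vee)q_j$ of the quantum Chevalley formula.

Let $A^+=H_T^*(F)[q_1,\dots,q_n]$, with the small quantum product of $F$, and let $A=A^+[q_1^{-1},\dots,q_n^{-1}]$. The ring $A$ is a finite free algebra over $\C[\xi,q^{\pm1}]$, generated by the $p_k$. It is generically \'etale, because $H_T^*(F)$ is generically \'etale over $\C[\ft]$. So $A$ is reduced, and $\partial/\partial\xi_j$ and $\partial/\partial q_k$ extend to its total ring of fractions. By homogeneity the Seidel elements lie in $A$, and they are units.

\begin{lemma}\label{lemS}
For all $j$ and $k$, we have $\displaystyle q_k\frac{\partial}{\partial q_k}\log S_{\alpha_j^\vee}=\frac{\partial p_k}{\partial\xi_j}$.
\end{lemma}

\begin{proof}
Choose a $\C[\ft]$-basis of $H_T^*(F)$, and let $[a]$ be the matrix of multiplication by $a$. Put $S=S_{\alpha_j^\vee}$ and write $\bS^F_{\alpha_j^\vee}=([S]+z\Sigma+O(z^2))\,t_{\alpha_j^\vee}$. By \eqref{eqqde}, this operator commutes with $-zq_k\,\partial/\partial q_k+[p_k]$. The coefficient of $z$ in the commutator is
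$$-q_k\frac{\partial[S]}{\partial q_k}+[p_k]\Sigma-\Sigma[p_k]+[S]\frac{\partial[p_k]}{\partial\xi_j}=0 .$$
For a derivation $\delta$, the difference $\delta[a]-[\delta a]$ is the commutator of $[a]$ with a matrix. Multiply the equation by $[b]$ for any $b\in A$ and take traces. All commutators drop out, and the lemma follows because the trace form is nondegenerate.
\end{proof}

Let $U^\vee$ be the unipotent subgroup of $L^\vee$ generated by the $e_j$ with $\alpha_j\in\Delta_P$. Consider the affine space $\sum_{\alpha_j\in\Delta_P}f_j+\ft+\mathrm{Lie}\,U^\vee$. By Kostant \cite[Theorem 1.2]{ko1}, the invariant polynomials of $L^\vee$ make it a trivial $U^\vee$-torsor over $\ft/W_P$. So by Proposition \ref{propkim}, there is a unique $u\in U^\vee(A^+)$ with $\Ad(u)\zeta=y_P$.

\begin{prop}\label{propE}
For each $\alpha_i\notin\Delta_P$ there is a root vector $E_i$ for $w_P\alpha_i^\vee$ which satisfies \eqref{eqnorm} and
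\begin{equation}\label{eqE}
\Ad(u^{-1})(q_ie_i)=\sum_{\alpha\in R^P}S_{\alpha^\vee}E_i^{[\alpha]} .
\end{equation}
\end{prop}

\begin{proof}
We use the element of the centralizer of $\zeta$ that appears in Kostant's solution of the Toda lattice \cite{ko2}. Choose a lift $\dot w\in L^\vee$ of $w_P$ such that $\Ad(\dot w^{-1})$ maps $\sum_{\alpha_j\in\Delta_P}e_j$ to $\sum_{\alpha_j\in\Delta_P}f_j$. View $q$ as the point of $T^\vee(A)$ with $q^{\alpha_k^\vee}=q_k$. Then $\Ad(q\dot w)^{-1}y_P$ lies in the affine space above, so it equals $\Ad(u')\zeta$ for a unique $u'\in U^\vee(A)$. Thus
$$g=u^{-1}q\dot wu'\in L^\vee(A)$$
centralizes $\zeta$. For regular $\xi$, the centralizer of $\zeta$ is a maximal torus of the negative Borel subgroup of $L^\vee$. Hence $g$ lies in this Borel subgroup. Let $\eta\in T^\vee(A)$ be its torus part. We compare $\eta$ with the Seidel elements in three steps.

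\emph{Step 1: $A$ is a domain with fraction field $\C(\xi,\eta)$.} For regular $\xi$, the point $\eta$ determines $g$. By the Bruhat decomposition, $g$ determines $u$ and $q$, hence $y_P$, hence $p$. So the map $(\xi,\eta):\mathrm{Spec}\,A\to\ft\times T^\vee$ is injective on the dense open set where $\xi$ is regular. Every component of the reduced scheme $\mathrm{Spec}\,A$ has dimension $2n$. So there is only one component, and the map is birational.

\emph{Step 2: $S_\nu=c^\nu\eta^\nu$ for some $c\in T^\vee(\C)$ and all $\nu\in Q^\vee$.} We compute the one-form $(\zeta,g^{-1}dg)$ in two ways. Since $g$ is in the negative Borel subgroup, it equals $\sum_j\xi_j\,d\log\eta^{\alpha_j^\vee}$. Since $g$ fixes $\zeta$ and $\Ad(q\dot wu')\zeta=y_P$, it also equals
$$-(\zeta,u^{-1}du)+\sum_kp_k\,d\log q_k+(\zeta,u'^{-1}du').$$
The first and last terms are exact, because $(\zeta,\cdot)$ restricts to a constant character of $\mathrm{Lie}\,U^\vee$. Apply $d$ and compare the coefficients of $d\xi_j\wedge d\log q_k$. We obtain
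$$q_k\frac{\partial}{\partial q_k}\log\eta^{\alpha_j^\vee}=\frac{\partial p_k}{\partial\xi_j}.$$
By Lemma \ref{lemS}, the ratio $S_\nu/\eta^\nu$ is killed by all $\partial/\partial q_k$. So it is algebraic over $\C(\xi)$, and by Step 1 it lies in $\C(\xi)$. This ratio and its inverse belong to $A$, so both are integral over $\C[\xi,q^{\pm1}]$. Therefore the ratio is a constant.

\emph{Step 3: $c$ is central in $L^\vee$.} Let $\alpha_j\in\Delta_P$. The coefficient of $f_j$ in the equation $\Ad(g)\zeta=\zeta$ shows that $\eta^{\alpha_j^\vee}\equiv1$ modulo $\alpha_j$. Proposition \ref{propshift} (2) shows that $S_{\alpha_j^\vee}\equiv1$ modulo $\alpha_j$. As $\alpha_j$ is not a unit of $A$, we get $c^{\alpha_j^\vee}=1$.

Now let $\alpha_i\notin\Delta_P$. Then $e_i$ is a lowest weight vector for $L^\vee$. So $E_i'=\Ad(\dot w^{-1})e_i$ is a highest weight vector, and it is fixed by $u'$. The element $g$ acts by $\eta^{\alpha^\vee}$ on the eigenline of $\mathrm{ad}\,\zeta$ labelled by $\alpha$. Hence
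$$\Ad(u^{-1})(q_ie_i)=\Ad(g)E_i'=\sum_{\alpha}\eta^{\alpha^\vee}E_i'^{[\alpha]}.$$
Every $\alpha^\vee$ that contributes differs from $\alpha_i^\vee$ by a sum of coroots of $L$. By Steps 2 and 3, equation \eqref{eqE} holds with $E_i=c^{-\alpha_i^\vee}E_i'$.

Finally we check \eqref{eqnorm}. For $x\in F^T$, the class $d_x(\alpha_i^\vee)$ is effective and has the same image in $G/P$ as $d_o(\alpha_i^\vee)$. So $S_{\alpha_i^\vee}/q_i\in A^+$. Consider the ring homomorphism $A^+\to\C[\ft]$ which sets all $q_k=0$ and restricts to $o$. It sends $y_P$ to $\zeta$, and hence $u$ to $1$. By \eqref{eqshift}, it sends $S_{\alpha_i^\vee}/q_i$ to $\prod_{\alpha\in R_P^+}(-\alpha)^{-\langle\alpha,\alpha_i^\vee\rangle}$. Take the component $[\alpha_i]$ of \eqref{eqE}, divide by $q_i$, and apply this homomorphism. Since $e_i^{[\alpha_i]}=e_i$, we get \eqref{eqnorm}.
\end{proof}

\subsection{End of the proof}
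Proposition \ref{propE} gives the existence of the $E_i$, and their uniqueness is clear. Keep $F=P/B$. Since $\deg q_k=2$, the graded isomorphism $\kappa|_{\sigma=0}$ fixes every $p_k$. So Proposition \ref{propkim} gives $\kappa^{-1}(I)=I(y)$ in $A$. The element $u$ fixes $f_i$ for $\alpha_i\notin\Delta_P$. Therefore \eqref{eqE} says that $\Ad(u^{-1})y=\mathcal L$, and we obtain
\begin{equation}\label{eqfinal}
\sum_{\nu\in\Lambda}I_\nu S_\nu=I(\mathcal L)
\end{equation}
for this fiber.

Expand the right side using $S_\mu\star S_\nu=S_{\mu+\nu}$. It becomes a finite sum $\sum_{\nu\in\Lambda}I'_\nu S_\nu$, with $I_\nu'\in\C(\ft)$ independent of $F$. In each height, \eqref{eqfinal} is a finite linear relation among the $S_\nu$. By Steps 1 and 2 above, the Seidel elements of $P/B$ are linearly independent over $\C(\ft)$. So $I_\nu=I_\nu'$ for all $\nu$. By Lemma \ref{lemuniv}, it follows that $\kappa^{-1}(I)=I(\mathcal L)$ for every $F$ and $\sigma$.

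The ring $QH^*(X)_{\bar\tau}$ is the quotient of $QH_G^*(X)_{\tau(\sigma)}$ by $(I_1,\dots,I_n)$. The presentations now follow from Theorem \ref{thmind} (2) and (3).\qed

\section{Conclusions for homogeneous bundles}

All quantum cohomology rings in this section are small, except in Remark \ref{remP}. For flag varieties, we get a tensor product decomposition without passing to an associated graded algebra.

\begin{cor}\label{corflag}
Let $B\subset P'\subset P$, and let $q$ denote the variables $q_i$ with $\alpha_i\notin\Delta_P$.
\begin{enumerate}
\item $QH_G^*(G/P)\cong H_L^*(\mathrm{pt})[q]$, and $QH^*(G/P)$ is the quotient of this ring by the elements $I_k\big(\xi+\sum_{j=1}^n f_j+\sum_{\alpha_i\notin\Delta_P} q_iE_i\big)$, $1\leq k\leq n$.
\item There is an isomorphism of algebras
$$QH_G^*(G/P')\cong QH_G^*(G/P)\otimes_{H_L^*(\mathrm{pt})}QH_L^*(P/P').$$
\end{enumerate}
\end{cor}

\begin{proof}
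For (1), take $F=\mathrm{pt}$. Then $S_{\alpha^\vee}=q_i$ whenever $E_i^{[\alpha]}\neq0$. For (2), take $F=P/P'$. By Theorem \ref{thmind} (3) and part (1), both sides are isomorphic to $QH^*_L(P/P')[q]$.
\end{proof}

Part (1) is a form of Peterson's presentation \cite{peterson, chow}. Over a Grassmannian, the relations for a general fiber can be written as one polynomial identity.

\begin{cor}\label{corgr}
Let $G=SL(m,\C)$ and $G/P=Gr(k,m)$, and suppose that $X$ is Fano. Let $x_1,\dots,x_m$ be the weights of $\C^m$, and put $a(u)=\prod_{i\leq k}(u-x_i)$ and $b(u)=\prod_{j>k}(u-x_j)$. Let $S_{ij}$ be the Seidel element of $F$ for the coroot of $x_i-x_j$. Then $QH^*(X)$ is the quotient of $QH^*_L(F)$, taken over $\C[\Eff]$, by the coefficients of the identity
$$a(u)b(u)\Big(1-(-1)^{m-k}\sum_{i\leq k<j}\frac{S_{ij}}{(u-x_i)(u-x_j)\,a'(x_i)\,b'(x_j)}\Big)=u^m .$$
\end{cor}

\begin{proof}
Let $\mathbf e_{ij}$ be the elementary matrices. We use the trace form, with $f_j=\mathbf e_{j+1,j}$ and $e_j=-\mathbf e_{j,j+1}$. The entries $(k,1)$ and $(m,k+1)$ of $(u-\zeta)^{-1}$ are $1/a(u)$ and $1/b(u)$. Taking residues, we see that the entry $(k,k+1)$ of $\mathbf e_{1m}^{[x_i-x_j]}$ is $1/(a'(x_i)b'(x_j))$. So \eqref{eqnorm} gives $E=(-1)^{m-k}\mathbf e_{1m}$. The lower left block of $\mathcal L$ is the rank one matrix $f_k$. Hence the Schur complement formula identifies the left side with $\det(u-\mathcal L)$.
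\end{proof}

\begin{example}
Let $V$ be an $L$-module with weights $\chi_1,\dots,\chi_r$, where $r\geq2$, and let $F=\PP(V)$. Let $h$ be the equivariant hyperplane class, and let $q_0$ be the Novikov variable of a line in $F$. Then $QH_T^*(F)$ is given by the relation $\prod_s(h+\chi_s)=q_0$. The Seidel element which rotates the $s$-th coordinate is $h+\chi_s$. Therefore
$$S_\nu=Q^{\bar\nu}\prod_{s=1}^r(h+\chi_s)^{\langle\chi_s,\nu\rangle},$$
where $\bar\nu\in N$ is the class with $h\cdot\bar\nu=0$ that projects to the class of $\nu$ in $H_2(G/P)$. Theorem \ref{thmrel} thus gives generators and relations for $QH^*(G\times^P\PP(V))$ in every Lie type, whenever this bundle is Fano. Example \ref{extoy} is the case $m=3$, $k=2$ and $S_{i3}=q_2(h+x_i)$ of Corollary \ref{corgr}.
\end{example}

\begin{remark}\label{remP}
The statements on big quantum cohomology apply to every equivariant morphism $X'\to G/P$ from a smooth projective $G$-variety. Indeed $X'=G\times^PF$ for a $P$-variety $F$. The homomorphisms $x\mapsto\lambda(s)x\lambda(s)^{-1}$ of $P$ extend to $s=0$, where they give the projection to $L$. They define a smooth projective $G$-equivariant family, whose fibers at $s=1$ and $s=0$ are $X'$ and the variety $X$ of section 2. So $X'$ and $X$ have the same equivariant Gromov-Witten invariants. The Novikov ring and the Fano condition must be those of $X$.
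\end{remark}

\section{Appendix}

\subsection{Proof of Proposition \ref{propshift} (2)}
Let $H$ be the group acting on $Y$, and let $\varphi:SL(2,\C)\to H$ be the homomorphism given by $\alpha$. Its image is connected, commutes with $\ker\alpha$, and contains a lift $\dot s$ of $s_\alpha$. So $s_\alpha\equiv\mathrm{id}$ modulo $\alpha$.

For the second congruence we recall the geometric description of $\bS^Y_\mu$ from \cite[\S3]{ir1}. Glue two copies of $Y\times\C$ by $(y,v)\sim(\mu(v)y,v^{-1})$. This gives a bundle over $\PP^1$, with fibers $Y_0$ and $Y_\infty$ over the two poles. The torus $T\times\C^*$ acts on the first chart by $(a,u)(y,v)=(ay,uv)$, so it acts on $Y_\infty$ through $a\mu(u)$. The equivariant genus zero invariants in section classes, with bulk insertions $\tau$, define a correspondence from $Y_0$ to $Y_\infty$. The operator $\bS^Y_\mu$ is this correspondence, followed by the identification $H^*_{T\times\C^*}(Y_\infty)\cong H_T^*(Y)[z]$ which comes from the automorphism $(a,u)\mapsto(a\mu(u),u)$.

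In our normalization, both the bulk class and the Novikov monomial of a section are obtained from the map of the bundle to the quotient stack $[Y/H]$. So they make sense for the $Y$-bundle associated to any equivariant principal $H$-bundle on $\PP^1$, and they are constant in families.

Take $\mu=\alpha^\vee$, and deform the gluing function to
$$\varphi\begin{pmatrix}v&s\\0&v^{-1}\end{pmatrix},\qquad s\in\C .$$
We get a smooth projective family. It is equivariant for the subtorus $T'=\{(a,u):\alpha(a)u=1\}$, which acts trivially on $s$. At $s=1$ we have
$$\begin{pmatrix}v&1\\0&v^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\v^{-1}&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}1&0\\v&1\end{pmatrix}.$$
The outer factors are $T'$-equivariant changes of trivialization on the two charts, and they are the identity over the poles. So the fiber at $s=1$ is $Y\times\PP^1$, where $Y$ is identified with $Y_0$ by the identity and with $Y_\infty$ by $\dot s$.

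The correspondence for the trivial bundle is $\bS^Y_0=\mathrm{id}$. By deformation invariance, the correspondence for $\alpha^\vee$ is therefore $\dot s_*$ in $T'$-equivariant cohomology. On $T'$, the automorphism $(a,u)\mapsto(a\,\alpha^\vee(u),u)$ equals $(a,u)\mapsto(s_\alpha(a),u)$, and it carries $T'$ to the subtorus $\{\alpha(a)=u\}$. Hence $\bS^Y_{\alpha^\vee}$ and $s_\alpha$ agree after restriction to this subtorus, that is, modulo $\alpha-z$.\qed

\end{document}
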